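# The classification of simply connected 7-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify closed simply connected smooth 7-manifolds up to diffeomorphism, spin or not, with arbitrary homology. We define two primary invariants and determine which values they take. The manifolds with marked homology and given primary invariants form a torsor under an abelian group, which we present by generators and relations. The difference of two such manifolds is a characteristic number of a bordism between them. For example, there are exactly $28\gcd(n,24)$ simply connected spin 7-manifolds with $H_2=\mathbb Z/n$ and $H_3=0$.

## 1. Introduction

Closed simply connected manifolds were classified in dimension 5 by Smale and Barden [Ba], and in dimension 6 by Wall, Jupp and Zhubr [Zh]. In dimension 7 the best previous results are the following.

- Crowley and Nordström [CN1], completing work of Wilkens and Crowley, classified the 2-connected manifolds. They also found the rational invariants of simply connected ones [CN2].
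- Kreck [K2], extending [KS, K1], gave a bordism criterion for diffeomorphism when $H_2$ is torsion free, and evaluated it for certain cohomology rings.
- Allowing torsion in $H_2$, Huang and Li [HL] determined the homotopy type of the suspension away from 2. Xu [Xu] studied diffeomorphism types with $H_3=0$ and $H_2$ of prime order, and records the classification as open even for rational homology spheres.

This paper removes all restrictions on the homology.

### Conventions

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. Abelian groups are finitely generated, and $A^*=\mathrm{Hom}(A,\mathbb Z)$. We write $u[Z]$ for evaluation on the fundamental class and $\sigma$ for signature.

Let $\gamma:A\to\Gamma A$ be Whitehead's universal quadratic map, and put $[a,b]=\gamma(a+b)-\gamma a-\gamma b$. For free $A$, the group $\Gamma A$ consists of the symmetric tensors in $A\otimes A$. The group $\Gamma(\mathbb Z/n)$ is cyclic of order $n\gcd(n,2)$.

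We also write $\gamma:H^{2k}(-;A)\to H^{4k}(-;\Gamma A)$ for the Pontryagin square [Wh, Th]. It is natural in pairs and in $A$, its polarization is the cup product $[u,u']$, and $\gamma(t\otimes a)=t^2\otimes\gamma a$ for integral $t$. On coboundaries, $\gamma(\delta u)=\delta\wp(u)$. Here $\wp$ is the Postnikov square, which is additive and killed by 2. For coefficients $\mathbb Z/m$ it is $\wp(u)=m\,u\cup\mathrm{Bock}(u)$.

### The invariants

Fix abelian groups $H,N$ and a homomorphism $w:H\to\mathbb Z/2$. A *marking* of a closed simply connected 7-manifold $M$ is a pair
$$x\in H^2(M;H),\qquad y\in H^3(M;N)$$
inducing isomorphisms $H_2M\cong H$ and $H_3M\cong N$, with $w(x)=w_2(M)$. Let $\mathcal M$ be the set of marked manifolds up to marking-preserving diffeomorphism. Every $M$ has a marking for some $(H,w,N)$.

Put $X=K(H,2)$. Let $B=B(H)$ be the homotopy pullback of $w_2:BSO\to K(\mathbb Z/2,2)$ and $w:X\to K(\mathbb Z/2,2)$, and put $B_N=B\times K(N,3)$. A $B$-manifold is a manifold with a lift of its stable tangent bundle to $B$. A marking determines a $B_N$-structure. We have $H_3B=0$, and $H_4B$ is
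$$Q=\{(m,g)\in\mathbb Z\oplus\Gamma H:\ m\equiv\Gamma(w)g \bmod 2\}$$
(see §2). The first coordinate is $p_1$. The fourth Wu class is
$$v(m,g)=\tfrac12\big(m+\Gamma(w)g\big)\in\mathbb Z/2,\qquad\text{where }\Gamma(w)g\in\mathbb Z/4 .$$
Put $Q_0=\ker v$, and let $\kappa\in H^4(B;Q)$ be the tautological class.

Let $A$ be a group with a surjection $v:A\to\mathbb Z/2$. A *form over $A$* is a triple $(L,\lambda,\alpha)$, where $\lambda$ is a symmetric bilinear form on a free abelian group $L$, and $\alpha:L\to A$ is a homomorphism with $\lambda(l,l)\equiv v\alpha(l)$ mod 2. Put
$$\mathcal W(A)=\big\langle (1,\gamma a):\ v(a)=1\big\rangle\subset\mathbb Z\oplus\Gamma A .$$

**The first invariant** is $c(M)=x_*[M]\in H_7(X)$. It lies in the image $\mathcal C$ of $\Omega_7(B)\to H_7(X)$.

**The second invariant.** Write $N=N_0/N_1$ with $N_0$ free. Let $S(N_i)$ be the group of forms $(N_i^*,\beta,\rho)$ over $Q$, under addition of $\beta$ and $\rho$. Put
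$$\mathcal L=\{(\beta,\rho)\in S(N_0):\ \beta\in N_0\otimes N_1\}\,/\,\mathrm{im}\,S(N_1).$$
The map $\beta:N_1^*\to N_0$ induces $\hat\beta:\mathrm{Ext}(N,\mathbb Z)\to\mathrm{Tors}\,N$. Let $\mathcal L^{ns}\subset\mathcal L$ be the subset where $\hat\beta$ is an isomorphism. In §4 we define $\ell(M)\in\mathcal L^{ns}$. It refines the linking form and the element $(y\kappa)[M]\in N\otimes Q$.

**The secondary group.** Given $c$ and $\ell=[\beta,\rho]$, let $\bar Q$ be the quotient of $Q$ by the elements
$$(0,b\cap c)\quad(b\in H^3(X;\mathbb Z)),\qquad \rho(\chi)\quad(\chi\in N^*\subset N_0^*).$$
Let $\Phi\subset\Gamma\bar Q$ be generated by the images of
$$\beta(\chi,\chi)\,\gamma\xi+[\xi,\rho(\chi)]\qquad(\xi\in Q_0,\ \chi\in N_0^*,\ \chi(N_1)\xi=0).$$
Let $\mathcal R$ be the image of
$$\Theta:\Omega_8(B)\to\mathbb Z\oplus\Gamma Q,\qquad\Theta(Z)=(\sigma(Z),\gamma(\kappa)[Z]),$$
and let $\bar{\mathcal R}$ be its image in $\mathbb Z\oplus\Gamma\bar Q$. Define
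$$\mathcal K(c,\ell)=\mathcal W(\bar Q)\,/\,(\bar{\mathcal R}+\Phi).$$
That this makes sense is part of the proof below.

### Results

**Theorem A (classification).** *Let $H,w,N$ be arbitrary.*

1. *The map $(c,\ell):\mathcal M\to\mathcal C\times\mathcal L^{ns}$ is onto.*
2. *Marked manifolds $M,M'$ with the same $(c,\ell)$ are $B_N$-bordant. The characteristic number (5.1) of any such bordism defines $d(M,M')\in\mathcal K(c,\ell)$, and $d(M,M')+d(M',M'')=d(M,M'')$.*
3. *For fixed $M$, the map $M'\mapsto d(M,M')$ is a bijection from the fibre over $(c,\ell)$ onto $\mathcal K(c,\ell)$.*

*In particular, two closed simply connected 7-manifolds are diffeomorphic if and only if they have markings with equal $c$, equal $\ell$ and $d=0$.*

The next theorem makes $\mathcal C$ and $\mathcal K$ purely algebraic. For a free abelian group $F$ with $w:F\to\mathbb Z/2$, let $J_k(F)$ be the group of rational polynomials $f$ of degree at most $k$ on $F^*$ such that $f(-t)=(-1)^kf(t)$, and $f(t)\in\mathbb Z$ whenever $t\equiv w$ mod 2. Choose a surjection $F\to H$ with $F$ free, and let $F_s$ be the $(s+1)$-fold fibre product of $F$ over $H$.

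**Theorem B.**

1. *$\mathcal C$ is isomorphic to the middle homology of $J_3(F_2)\to J_3(F_1)\to J_3(F_0)$, where the maps are the alternating sums of the face maps. If $w$ vanishes on $\mathrm{Tors}\,H$, as it does in the spin case, then $\mathcal C$ consists of the classes annihilated by all $Sq^2u+wu$ with $u\in H^5(X;\mathbb Z/2)$ and all $\mathcal P^1u$ with $u\in H^3(X;\mathbb Z/3)$.*
2. *$\mathcal R$ is generated by the following three families.*

**(R1)** For $\sigma\in\mathbb Z$ and $f\in J_4(F)$, write
$$f(t)=\frac{\mu(t,t,t,t)-2\pi(t,t)}{384}+\frac{s-4\sigma}{896}$$
with $\mu,\pi$ symmetric and multilinear. The rational dual of $Q(F)=H_4B(F)$ is spanned by $p_1$ and the products $tt'$ with $t,t'\in F^*$. The formulas
$$\vartheta(p_1,p_1)=s,\qquad\vartheta(p_1,tt')=\pi(t,t'),\qquad\vartheta(t_1t_2,t_3t_4)=\mu(t_1,t_2,t_3,t_4)$$
define $\vartheta\in\Gamma Q(F)$. Take the image of $(\sigma,\vartheta)$.

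**(R2)** $\big(1,\gamma(2,\gamma a)\big)$, for $a\in H$ with $2a=0$ and $w(a)=0$.

**(R3)** $\big(0,[(3,\gamma a),q]+2\gamma q\big)$ with $q=(0,[a,a'])$, for $a,a'\in H$ with $2a=2a'=0$, $w(a)=1$ and $w(a')=0$.

**Corollary C.**

1. *Let $\Sigma$ be the Milnor sphere. Then $M\#k\Sigma\cong M$ as marked manifolds if and only if $(8k,0)=0$ in $\mathcal K$.*
2. *For $n\ge1$ there are exactly $28\gcd(n,24)$ diffeomorphism classes of closed simply connected spin 7-manifolds with $H_2=\mathbb Z/n$ and $H_3=0$.*
3. *For a prime $p\geq5$ there are exactly $112$ with $H_2=(\mathbb Z/p)^2$ and $H_3=0$.*

Unmarked diffeomorphism classes are the orbits of $\mathcal M$ under changes of marking. As with cubic forms in dimension 6, we do not give normal forms for these orbits in general.

The framework is Kreck's modified surgery. The main new step is to let bordisms carry the class $y$. After surgery they then have a unimodular intersection form, whatever the torsion in $M$. A similar device is used for 3-manifolds in [CGO]. We use repeatedly that an $n$-manifold with a $B'$-structure, $B'$ of finite type, is bordant rel boundary to one whose map to $B'$ is $\lfloor n/2\rfloor$-connected [K1].

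## 2. Handles and forms

Since $H_3X=0$, $H_4X=\Gamma H$ and $H_5X$ is finite, the fibration $BSpin\to B\to X$ gives $H_3B=0$ and an exact sequence $0\to\mathbb Z\to H_4B\to\Gamma H\to0$. The class $p_1$ takes the value 2 on a generator of $\mathbb Z$. The descriptions of $Q$ and $v$ now follow from $\gamma(w_2)=p_1+2w_4$ mod 4 and $v_4=w_4+w_2^2$.

Suppose $Y$ is simply connected and $x_*:H_2Y\cong H$. Then $H_4(X,Y)=\pi_3Y$, and the pair $(X,Y)$ gives Whitehead's exact sequence [Wh]
$$\pi_4Y\to H_4Y\xrightarrow{x_*}\Gamma H\to\pi_3Y\to H_3Y\to0.\tag{2.1}$$

**Lemma 2.1.** *Let $Y$ be a closed simply connected 7-dimensional $B$-manifold with $x_*:H_2Y\cong H$, and let $(L,\lambda,\alpha)$ be a form over $Q$. By attaching 4-handles to $Y\times I$ along null-homologous spheres one obtains a $B$-manifold $W$ and an inclusion $L\subset H_4W$ such that $L\cong H_4(W,Y)$, the intersection form on $L$ is $\lambda$, and $\kappa|L=\alpha$.*

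*Proof.* Let $\alpha$ take the values $(m_i,g_i)$ on a basis. Attach the $i$-th handle along the image of $g_i$ in $\pi_3Y$. The class $x$ extends uniquely, for any framing. The core and $g_i$ have the same image in $H_4(X,Y)$, so the core lifts to $A_i\in H_4W$ with $x_*A_i=g_i$.

Tubing the $i$-th attaching sphere to a meridian of the $j$-th changes $A_i\cdot A_j$ by $\pm1$ and preserves $x_*A_i$. This corrects the off-diagonal entries. Reframing changes $(A_i\cdot A_i,\,p_1(A_i))$ by the Euler and Pontryagin numbers of any rank 4 bundle over $S^4$, that is, by any $(a,b)$ with $b\equiv2a$ mod 4. The required change has this form, because the actual and the desired values both satisfy the parity condition. ∎

**Lemma 2.2.** *Let $W^8$ be a simply connected $B$-manifold with $x_*:H_2W\cong H$. Classes $A_i\in H_4W$ with $\kappa(A_i)=0$ and $A_i\cdot A_j=0$ for all $i,j$ are represented by disjoint copies of $S^4\times D^4$.*

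*Proof.* They are spherical by (2.1), and the Whitney trick gives disjoint embeddings. The normal bundles have zero Euler and Pontryagin numbers, so they are trivial. ∎

For a unimodular form over $A$, put $\theta(L)=(\sigma(\lambda),\Gamma(\alpha)\lambda^{-1})\in\mathbb Z\oplus\Gamma A$. A *Lagrangian* is a half-rank summand on which $\lambda$ and $\alpha$ vanish. For $v(a)=1$, let $\pm\langle a\rangle$ be the rank one form with matrix $(\pm1)$ and $\alpha(1)=a$. The next lemma is a version of a theorem of Crowley and Nagy [CNa].

**Lemma 2.3.** *The values of $\theta$ make up $\mathcal W(A)$. If $\theta(L)=0$, then $L$ has a Lagrangian after adding forms $\langle a\rangle\oplus-\langle a\rangle$.*

*Proof.* Adding one such form makes $\lambda$ odd and indefinite, hence diagonalizable. This proves the first claim.

For the second, write $A=P/P'$ with $P$ free, and lift $\alpha$ to $\tilde\alpha:L\to P$. Then $\vartheta=\Gamma(\tilde\alpha)\lambda^{-1}$ lies in the kernel of $\Gamma P\to\Gamma A$. This kernel is generated by the $\gamma r$ and $[r,a]$ with $r\in P'$, $a\in P$.

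Adding $\pm(\langle a+r\rangle\oplus-\langle a\rangle)$, where $v(a)=1$, changes $\vartheta$ by $\pm(\gamma r+[r,a])$. Let $I$ be the subgroup generated by these changes. Taking differences shows that $[r,a]\in I$ when $v(a)=0$. So $\gamma$ is additive on $P'$ modulo $I$, and we can arrange that $\vartheta=\gamma r$ for some $r\in P'$.

Let $\tilde v\in P^*$ lift $v$. Then $\tilde v\tilde\alpha$ is characteristic for $\lambda^{-1}$. Hence $\chi(r)^2\equiv\chi(r)\tilde v(r)\equiv0$ mod 2 for all $\chi\in P^*$, and so $r=2a$ for some $a$. Van der Blij's lemma gives $4\tilde v(a)^2\equiv\sigma=0$ mod 8. Thus $v(a)=0$ and $\gamma r=[r,a]\in I$, so we can arrange that $\vartheta=0$.

The image of $P^*\to L^*\cong L$ is now isotropic. As $\lambda$ is unimodular of signature zero, this image lies in a half-rank isotropic summand. That summand is orthogonal to the image, so $\tilde\alpha$ vanishes on it. ∎

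## 3. The group $\Omega_7(B)$

Write $H=\bigoplus\mathbb Z/n_i$, with each $n_i$ zero or a prime power. Put $K_i=K(\mathbb Z/n_i,2)$, with fundamental class $x_i$. After a change of basis, either $w=0$ or $w=x_1$ mod 2. For $n_i\neq0$, let $b_i\in H^3(K_i;\mathbb Z)$ be the Bockstein of $x_i$, and put $z_i=Sq^2b_i$. We use the same letters for reductions.

We need the following facts from the calculations of Serre and Cartan [Ca].

- $H^*(X;\mathbb Z/2)$ is polynomial on the nonzero classes among $x_i,b_i,z_i$ and on generators of degree at least 9. We have $Sq^1x_i=(n_i/2)b_i$, $Sq^1z_i=b_i^2$ and $Sq^2z_i=0$.
- For $n_i\ne0$, the groups $H_2,H_4,H_6$ of $K_i$ come from $\mathbb CP^\infty$, and $H_3=0$. The groups $H_5$ and $H_8/H_8(\mathbb CP^\infty)$ have order $\gcd(n_i,2)$ and are detected by $z_i$ and $b_iz_i$. The group $H_7$ has order $\gcd(n_i,6)$ and is detected by $x_iz_i$ or $\mathcal P^1b_i$.
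- The mod 2 class $x_ib_i$ (if $4\mid n_i\neq0$), or $x_ib_i+z_i$ (if $n_i=2$), is the reduction of an integral torsion class.

There is a natural spectral sequence $H_p(X;\Omega_q^{Spin})\Rightarrow\Omega_{p+q}(B)$. Its differential $d_2$ on rows 0 and 1 is dual to $D=Sq^2+w$, after reduction mod 2 in row 0 [Te]. Hence $E^3_{p,2}$ is dual to the kernel of $D$ on $H^p=H^p(X;\mathbb Z/2)$, and $E^3_{p,1}$ is dual to
$$\{u\in H^p:\ Du\text{ vanishes on integral homology}\}/DH^{p-2}.$$

We will use the following fact several times.

$(*)$ *Let $\partial$ be the derivation of $\mathbb F_2[t_1,\dots,t_r]$ with $\partial t_i=t_i^2$, and let $l$ be linear. Then $\partial+l$ has no homology in positive degrees, and none at all if $l\ne0$.*

To see this, change coordinates so that $l\in\{0,t_1\}$ and apply the Künneth formula.

**Proposition 3.1.** *The map $\Omega_7(B)\to H_7(X)$ is injective.*

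*Proof.* Since $H_3X=0$, we must show that $E^\infty_{6,1}=E^\infty_{5,2}=0$. Put $w_3=Sq^1w$.

A class in $H^5$ has the form $u=\sum(l_jb_j+a_jz_j)$, with $l_j$ linear in the $x_i$ and $a_j\in\mathbb F_2$. The coefficient of $z_j$ in $Du$ is $l_j+a_jw$. So $E^3_{5,2}$ is detected by the classes $Db$ with $b\in H^3(X;\mathbb Z)$.

Suppose $u\in H^6$ and $Du$ vanishes on integral homology. Restrict to the product of the $\mathbb CP^\infty$'s and apply $(*)$. After subtracting an element of $DH^4$, the class $u$ is a quadratic polynomial in the $b_i$. Then $0=Sq^1Du=(\partial+w_3)u$, where $\partial b_i=b_i^2$. By $(*)$, $u=b^2+w_3b$ for some $b$. So these classes detect $E^3_{6,1}$.

Now map $X$ by $(w,b)$ to $Y=K(\mathbb Z/2,2)\times K(\mathbb Z,3)$. The spectral sequence over $Y$ converges to $\Omega^{SO}_*(K(\mathbb Z,3))$. In degree 7 this group has no 2-torsion, since the ordinary Atiyah–Hirzebruch terms are $H_7=\mathbb Z/3$ and $H_3\otimes\Omega^{SO}_4=\mathbb Z$, and the latter is detected by $p_1b$. The kernel of $\Omega_7(B)\to H_7X$ is a finite 2-group, so it maps to zero. It therefore suffices to show that our detecting classes vanish on all boundaries in the spectral sequence over $Y$.

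Only $d_2$ enters $E_{6,1}$, and
$$D(b^2+w_3b)=Sq^1(wSq^2b)+(Sq^2w_3+ww_3)\,b$$
is the reduction of an integral torsion class. This settles $b^2+w_3b$.

For $Db$, split off the spectral sequence of $K(\mathbb Z/2,2)$. In the complementary summand $E^3_{5,2}=\mathbb Z/2$, detected by $Db$, so it is enough to show $E^\infty_{5,2}\ne0$ there. The class $A=8\,\mathbb CP^2$ has filtration at most 2 over $K(\mathbb Z/2,2)$, because $E^2_{4,0}$ and $E^2_{3,1}$ have orders 4 and 2. So $A\times S^3$ has filtration at most 5, and it has $p_1b=24$. The classes of filtration at most 4 are multiples of $K3\times S^3$, which has $p_1b=\pm48$. ∎

**Lemma 3.2.** *If $F$ is free, then $\Omega_5(B(F))=\Omega_7(B(F))=0$. The polynomial $f(t)=(e^{t/2}\hat A)[Z]$ gives isomorphisms*
$$f:\Omega_6(B(F))\cong J_3(F),\qquad(\sigma,f):\Omega_8(B(F))\cong\mathbb Z\oplus J_4(F).$$

*Proof.* Choose $t_0\equiv w$ in $F^*$. Let $T$ be the Thom spectrum of the corresponding line bundle over $K(F,2)$, with bottom cell in degree 0. Then $\Omega_*(B(F))=MSpin_*(T)$. The fibre of $MSpin\to ko$ is 7-connected, with $\pi_8$ generated by $\mathbb HP^2$ [ABP]. So it suffices to compute $ko_n(T)$ for $5\le n\le8$.

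If $w=0$, take $t_0=0$ and split off the bottom cell, which contributes exactly the constants in $J_4$. On what remains, $(*)$ and the Atiyah–Hirzebruch spectral sequence give $ko_{\rm odd}=0$. The cofibration $\Sigma ko\to ko\to ku$ then gives exact sequences
$$0\to ko_{2k}\to ku_{2k}\to ko_{2k-2}\to0.$$
Following the last map by complexification and the Bott map, both injective here, gives $1-\psi$, where $\psi$ is complex conjugation. So $ko_{2k}$ is the subgroup fixed by $\psi$.

Pair $ku_{2k}(T)$ with the Thom class times the line bundle of class $(t-t_0)/2$. On manifolds this gives $f(t)$. The standard basis gives the products of binomial coefficients of total degree at most $k$. So $ku_{2k}(T)$ is the group of all polynomials of degree at most $k$ that are integral on $t_0+2F^*$. By the Chern character, $\psi$ acts by $f(t)\mapsto(-1)^kf(-t)$. ∎

Call a class in $\Omega_8(B)$ or $H_8(X)$ *free* if it comes from $B(F)$ or $K(F,2)$. This does not depend on the surjection $F\to H$.

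**Proposition 3.3.** *$\Omega_7(B)\cong\pi_1J_3(F_\bullet)$. A class in $\Omega_8(B)$ is free if its image in $H_8(X)$ is free.*

*Proof.* We use the method of Dold and Puppe [DP]. The simplicial space $K(F_\bullet,2)$ realizes to $X$. Base change and the formation of Thom spectra commute with realization. So there is a spectral sequence
$$\pi_s\Omega_t(B(F_\bullet))\Rightarrow\Omega_{s+t}(B),$$
which maps to the analogous one for $H_*(X)$.

We have $F_s\cong F\oplus R^s$ with $R=\ker(F\to H)$. A monomial of degree $j<s$ misses one copy of $R$, so it is degenerate. Thus the normalized chains of $H_{2j}(K(F_\bullet,2);A)$, and of its subquotients, vanish in degrees above $j$. Hence $E^2_{s,t}=0$ for $s>t/2$. With Lemma 3.2 this gives
$$\Omega_7(B)=\pi_1J_3,\qquad\Omega_8(B)/\text{free}=\pi_2J_3,\qquad H_8(X)/\text{free}=\pi_2H_6,$$
where $H_6$ stands for $H_6(K(F_\bullet,2))$.

The kernel of $J_3\to H_6$ consists of linear polynomials, so its $\pi_2$ vanishes. The cokernel embeds by $d_2$ in $H_4(K(F_\bullet,2);\mathbb Z/2)$, so its $\pi_3$ vanishes. Hence $\pi_2J_3\to\pi_2H_6$ is injective. ∎

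**Proof of Theorem B(1).** The first assertion follows from Propositions 3.1 and 3.3. The conditions in the second are necessary by the Wu formulas. For $\mathcal P^1$, note that $u$ is the reduction of an integral torsion class $b$, and $p_1b[M]=0$.

For sufficiency, write $X=K(H',2)\times\prod K_j$, with $H'$ free and carrying $w$. The spectral sequence of [Te] and the conditions split into summands indexed by the sets $S$ of factors $K_j$ involved.

If $S$ is empty, $H_7=0$. If $S=\{j\}$, the summand of $H_7$ is $(H'\otimes H_5K_j)\oplus H_7K_j$. It is detected by the classes $D(x_ib_j)$, $D(x_jb_j)$ and $\mathcal P^1b_j$, so the conditions force this component to vanish. If $|S|\ge2$, then $E^2_{2,4}=0$, and $E^3_{4,2}=0$ because $D(x_jx_k)\neq0$ whenever $x_jx_k\ne0$. So every $d_2$-cycle in $H_7$ survives. ∎

## 4. The linking invariant and realization

A *filling* is an 8-dimensional $B$-manifold $Z$ with a map $u:Z\to K(N_1,4)$ and a null-homotopy, over $\partial Z$, of its composite into $K(N_0,4)$. The fibre of $K(N_1,4)\to K(N_0,4)$ is $K(N,3)$. So a filling determines classes
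$$y\in H^3(\partial Z;N),\qquad U\in H^4(Z,\partial Z;N_0).$$
Put
$$\beta=(Uu)[Z]\in N_0\otimes N_1,\qquad\rho=(U\kappa)[Z]\in N_0\otimes Q.$$
In $N_0\otimes N_0$ we have $\beta=U^2[Z]$. So $\beta$ is symmetric, and $(\beta,\rho)\in S(N_0)$ by the Wu formula.

Let $\tilde\Omega_7$ be the kernel of the split surjection $\Omega_7(B_N)\to\Omega_7(B)$.

**Proposition 4.1.** *The rule $[\partial Z,y]\mapsto[\beta,\rho]$ is an isomorphism $\tilde\Omega_7\to\mathcal L$.*

*Proof.* By stability, $\Omega_7(B\times K(N_1,4))=\Omega_7(B)\oplus H_3(B;N_1)$, and $H_3(B;N_1)=0$. So every class in $\tilde\Omega_7$ has a filling. Two fillings with bordant boundaries glue to a closed filling, whose pair comes from $S(N_1)$. So the map is a well-defined homomorphism.

For surjectivity, apply Lemma 2.1 to $(N_0^*,\beta,\rho)$. A suitable $Y$ exists by surgery on $S^7$. Let $U$ be Poincaré dual to $N_0^*\subset H_4W$. Its image in $H^4(W,Y;N_0)=N_0\otimes N_0$ is $\beta$, which lifts to a class $u$ with coefficients in $N_1$. So $W$ is a filling with pair $(\beta,\rho)$.

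Apply the same construction to an element of $S(N_1)$, double $W$, and extend $U$ by zero. This shows that closed fillings realize all of $S(N_1)$.

For injectivity we may therefore assume that $Z$ has $\beta=0$ and $\rho=0$. After interior surgery, Lemma 2.2 applies to the Poincaré duals of the components of $U$. Remove the resulting copies of $S^4\times D^4$. On the complement $U$ vanishes rel $\partial Z$, so the null-homotopy extends, and hence so does $y$. Thus $\partial Z$ is $B_N$-bordant to copies of $S^4\times S^3$. Any $B_N$-structure on $S^4\times S^3$ extends over $D^5\times S^3$. ∎

Define $\ell(M,x,y)$ to be the image of $[M,x,y]-[M,x,0]$ in $\mathcal L$. Propositions 3.1 and 4.1 give
$$(c,\ell):\Omega_7(B_N)\xrightarrow{\ \cong\ }\mathcal C\oplus\mathcal L.\tag{4.1}$$
For $\psi\in\mathrm{Ext}(N,A)=H^4(K(N,3);A)$, write $\psi(y)$ for its pullback. Since $U$ reduces to $\pm\delta y$ modulo $N_1$, we have
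$$\rho\equiv\pm(y\kappa)[M]\ \text{ in }N\otimes Q,\qquad\hat\beta(\psi)=\pm\big(y\,\psi(y)\big)[M].\tag{4.2}$$
For marked $M$, Poincaré duality now shows that $\ell(M)\in\mathcal L^{ns}$.

**Proof of Theorem A(1).** Represent a class in $\mathcal C\times\mathcal L^{ns}$ by a 3-connected map $M\to B_N$. Then $H_2M\cong H$ and $y_*:H_3M\to N$ is onto. By (4.2) the isomorphism $\hat\beta$ factors through $y_*$, so $y_*$ splits.

We kill its kernel as in [KM]. Surgery on a 3-sphere in the kernel, with any framing, preserves the bordism class and the properties just listed. If the kernel has a summand $\mathbb Z$, surgery on its generator removes that summand from $H_3M$.

Otherwise take a sphere whose class in the kernel has order $m>1$, and let $M_0$ be its complement. Let $G\subset H_3M_0$ be the preimage of $\mathrm{Tors}\,H_3M$. It has rank one. Because the linking form is nonsingular, linking number with the sphere maps $G$ onto $\frac1m\mathbb Z$, with kernel of order $|\mathrm{Tors}\,H_3M|/m$.

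Choose the framing so that the longitude has linking number $r\in[0,1)$. After surgery the torsion of $H_3$ is that of $G/\langle\text{longitude}\rangle$. Its order is $r\,|\mathrm{Tors}\,H_3M|$ if $r>0$, and at most $|\mathrm{Tors}\,H_3M|/m$ if $r=0$.

Each step lowers $(|\mathrm{Tors}\,H_3|,\ \mathrm{rank}\,H_3)$ lexicographically. So the process ends with a marked manifold. ∎

## 5. The secondary invariant

Let $M$ be marked. The map $M\to B_N$ is an isomorphism on homology and cohomology in degrees at most 3, with all coefficients. By (4.2) and duality,
$$\bar Q=Q/\kappa(H_4M).$$
The map $v$ descends to $\bar Q$ because $v_4(M)=0$. Bars will denote reduction to $\bar Q$.

The class $\bar\kappa$ vanishes on $H_4M$. So on $M$ it equals $\varepsilon(y)$ for a unique
$$\varepsilon=\textstyle\sum\psi_i\otimes q_i\in\mathrm{Ext}(N,\mathbb Z)\otimes\bar Q=\mathrm{Ext}(N,\bar Q).$$
Put $k=\bar\kappa-\varepsilon(y)\in H^4(B_N;\bar Q)$. It vanishes on a marked manifold $M'$ exactly when $k\cap[M']=0$ in $H_3(B_N;\bar Q)$. So it vanishes on every marked manifold bordant to $M$.

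Let $W$ be a $B_N$-bordism from $M$ to a marked manifold $M'$. Call a lift $\hat k\in H^4(W,\partial W;\bar Q)$ of $k$ *normalized* if
$$\big(\hat k\,\psi(y)\big)[W]=0\quad\text{for all }\psi\in\mathrm{Ext}(N,\mathbb Z).$$
Using a normalized lift, define
$$\theta(W)=\big(\sigma(W),\ \gamma(\hat k)[W]\big)\in\mathbb Z\oplus\Gamma\bar Q.\tag{5.1}$$

**Lemma 5.1.** *Normalized lifts exist, and $\theta(W)$ does not depend on the choice. It is invariant under bordism rel boundary and additive under composition.*

*Proof.* The restriction $H^3(W;\bar Q)\to H^3(M';\bar Q)$ is onto. So any two lifts differ by $\delta u$ with $u\in H^3(M;\bar Q)$. Adding $\delta u$ changes $(\hat k\psi(y))[W]$ by $\pm(u\psi(y))[M]$.

Poincaré duality identifies the classes $\psi(y)$ with $\mathrm{Tors}\,H_3M$, and there is an exact sequence
$$0\to H^3(M;\mathbb Z)\otimes\bar Q\to H^3(M;\bar Q)\to\mathrm{Hom}(\mathrm{Tors}\,H_3M,\bar Q)\to0.$$
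So normalized lifts exist, and two of them differ by $\delta u$ with $u\in H^3(M;\mathbb Z)\otimes\bar Q$. Then $\gamma(\delta u)=0$. Also $[\hat k,\delta u]=0$, since $k|M=0$. This proves independence.

Given a bordism $T$ rel boundary, choose one lift on $(T,\partial W)$. Both ends have the same fundamental class in $H_8(T,\partial W)$. So the lift can be normalized on both at once, and gives the same number on both.

For a composite bordism, the sum of the two normalized lifts is a lift of $k$, by Mayer–Vietoris and the surjectivity noted above. It is normalized, and the product of its two summands is zero. The assertions about signatures follow from Novikov additivity. ∎

**Lemma 5.2.** *As $W$ varies with $M,M'$ fixed, $\theta(W)$ runs through exactly one coset of $\bar{\mathcal R}+\Phi$.*

*Proof.* For $u\in H^3(M;Q_0)$, put
$$\phi(u)=\big(\wp(\bar u)+[\bar u,\bar\kappa]\big)[M].$$
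This is additive in $u$, and it vanishes on $H^3(M;\mathbb Z)\otimes Q_0$ by the definition of $\bar Q$. Modulo that subgroup, $H^3(M;Q_0)$ is generated by the classes $\chi(y)\xi$, with $\chi,\xi$ as in the definition of $\Phi$. By (4.2) and the formula for $\wp$, their values under $\phi$ are the generators of $\Phi$, up to sign. So $\mathrm{im}\,\phi=\Phi$.

Any other bordism is bordant rel boundary to $W\sqcup Z$ with $Z$ closed. Define
$$h_Z:\mathrm{Ext}(N,\mathbb Z)\to Q,\qquad h_Z(\psi)=(\kappa\,\psi(y))[Z].$$
Since $\psi(y)$ is an integral torsion class, $vh_Z(\psi)=\psi(y)^2[Z]=0$. So we can choose $u\in H^3(M;Q_0)$ with $(u\psi(y))[M]=h_Z(\psi)$ for all $\psi$.

With a suitable sign, $\hat k\pm\delta\bar u$ on $W$ and $k$ on $Z$ form a normalized lift. Products of integral torsion classes vanish on $[Z]$, so $\gamma(\varepsilon(y))[Z]=0$. Therefore
$$\gamma(k)[Z]=\gamma(\bar\kappa)[Z]-\sum[\bar h_Z\psi_i,q_i]=\gamma(\bar\kappa)[Z]-[\bar u,\bar\kappa][M].$$
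Since $2\wp=0$, we obtain
$$\theta(W\sqcup Z)-\theta(W)=\bar\Theta(Z)-(0,\phi(u)).$$

Manifolds with $y=0$ realize all of $\mathcal R$, with $h_Z=0$. So it remains to realize every homomorphism $\mathrm{Ext}(N,\mathbb Z)\to Q_0$ as some $h_Z$. It suffices to treat a summand $\mathbb Z/m$ of $N$ and a value $\xi\in Q_0$ with $m\xi=0$.

For the group $\mathbb Z$ in place of $N$, Proposition 4.1 says that $(Y,t)\mapsto(t\kappa)[Y]$ is an isomorphism $\tilde\Omega_7\cong Q_0$. Let $(Y,t)$ correspond to $\xi$. Then $Y$ bounds a $B$-manifold $Z_1$, and $(Y,mt)$ bounds some $(Z_2,t')$. Glue these to form $Z$. Extend $t$ to an integral cochain $\tilde t$ on $Z_1$. The cochains $m\tilde t$ and $t'$ fit together to give a cocycle mod $m$, whose Bockstein is the Mayer–Vietoris coboundary of $t$. The product of this Bockstein with $\kappa$ evaluates to $\pm\xi$, as required. ∎

Call $W$ *tight* if it is simply connected and both ends induce isomorphisms on $H_i$ for $i\le3$. A bordism with $W\to B_N$ 4-connected is tight. So surgery makes every bordism tight without changing $\theta$.

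**Lemma 5.3.** *If $W$ is tight, then $L=H_4W/\mathrm{im}\,H_4M$, with the intersection form and $\alpha=\bar\kappa$, is a unimodular form over $\bar Q$, and $\theta(W)=\theta(L)$. If it has a Lagrangian, then $M\cong M'$ as marked manifolds.*

*Proof.* The groups $H_i(W,M)$ and $H_i(W,M')$ vanish for $i\le3$. By duality both are free, concentrated in degree 4, and perfectly paired. The group $H_4W$ maps onto both. So the images of $H_4M$ and $H_4M'$ both equal the radical of the intersection form, and $L=H_4(W,M)$ is unimodular.

Lift dual bases of $L$ to classes $A_i,A_i'\in H_4W$, and put $\hat k=\sum PD(A_i')\otimes\alpha(A_i)$. Its image in $H^4(W;\bar Q)$ and the class $k$ both come from $H^4(W,M;\bar Q)=\mathrm{Hom}(L,\bar Q)$, where both are $\alpha$. So $\hat k$ is a lift of $k$. It is normalized because each $\psi(y)$ is an integral torsion class. Finally, $\gamma(\hat k)[W]=\Gamma(\alpha)\lambda^{-1}$.

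A basis of a Lagrangian lifts to classes in $H_4W$ on which $\kappa$ vanishes, because $H_4M$ maps onto the kernel of $Q\to\bar Q$. Represent these classes as in Lemma 2.2, and do surgery. Removing the tubes cuts $H_4(W,M)$ down to the Lagrangian, and the copies of $D^5\times S^3$ kill it. The result is a simply connected $h$-cobordism over which $x$ and $y$ extend. The $h$-cobordism theorem gives the required diffeomorphism. ∎

**Proof of Theorem A(2), (3).** Bordisms exist by (4.1). By Lemmas 2.3 and 5.3, $\theta(W)\in\mathcal W(\bar Q)$. By Lemmas 5.1 and 5.2, $\bar{\mathcal R}+\Phi\subset\mathcal W(\bar Q)$, and the class $d(M,M')$ of $\theta(W)$ in $\mathcal K$ is well defined and additive.

Given a unimodular form over $\bar Q$, lift it to $Q$ and apply Lemma 2.1 with $Y=M$. The class $y$ extends, because the attaching spheres are null-homologous. Let $M'$ be the other end. Unimodularity makes $H_4W\to H_4(W,M')$ onto, so $H_3M'\cong H_3W$. Thus $M'$ is marked and $W$ is tight, with the given form. Hence $d(M,-)$ is onto.

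Suppose $d(M,M')=0$. By Lemma 5.2 there is a tight bordism $W$ with $\theta(W)=0$. By Lemma 2.3 its form acquires a Lagrangian after adding a form $L_0$ that itself has one. Realize $L_0$ by a tight bordism $W_0$ from $M'$ to some $M''$. Lemma 5.3, applied to $W\cup W_0$ and to $W_0$, gives $M\cong M''\cong M'$. By additivity, $d(M,-)$ is injective. ∎

## 6. Closed 8-manifolds: proof of Theorem B(2)

In dimension 8 we have $\hat A=(p_1^2-4\sigma)/896$. So Lemma 3.2 shows that (R1) is the image under $\Theta$ of the free classes.

By the Künneth formula and the facts in §3, $H_8(X)/\text{free}$ is a sum of three kinds of terms: those from $H_8K_i$, those from $\mathrm{Tor}(H_2K_i,H_5K_j)$, and the double Tor of three groups $H_2$. By Proposition 3.3, a class $Z\in\Omega_8(B)$ is therefore free if all of the following vanish:
$$m_{ij}=(b_iz_j)[Z]\in\mathbb Z/2,\qquad s_{ijk}=(x_ib_jb_k)[Z]\in\mathbb Z/n_i .$$
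There is one $s_{ijk}$ for each set of three distinct finite summands belonging to the same prime. We order the set so that $n_i$ is least, with $i=1$ if possible.

We now construct enough classes to cancel these numbers, and compute $\Theta$ on each.

### Step 1: the manifold $G_2/SO(4)$

This manifold is spin. Orient it so that $\sigma=1$. Let $V$ be its tautological rank 3 bundle, and put $x=w_2(V)$, $b=w_3(V)$. Its mod 2 cohomology is $\mathbb F_2[x,b]/(x^3+b^2,\,x^2b)$ [BH, §17]. Thus $bSq^2b=xb^2\ne0$.

The bundles $V$, $V^\perp$ and the tangent bundle have roots
$$2s;\qquad t\pm s;\qquad t\pm s,\ t\pm3s.$$
As $V\oplus V^\perp$ is trivial, $t^2=-3s^2$. Hence $p_1=2p_1(V)$ rationally. Positive scalar curvature gives $\hat A=0$, so $p_1(V)^2$ evaluates to 1. Also $\gamma(x)=p_1(V)$ mod 4.

Push forward along $\mathbb Z/2\to H$, $1\mapsto a$, where $w(a)=0$. Up to integral torsion classes, $\kappa=p_1(V)\otimes(2,\gamma a)$. We obtain a class $G(a)$ on which $\Theta$ is (R2).

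### Step 2: classes from Moore spaces

Suppose $H=H'\oplus\mathbb Z/n$, where the last summand has coordinate $x_2$ and lies in $\ker w$. Let $P=S^2\cup_ne^3$. Let $V\in\Omega_5(B(H'))$ satisfy $nV=0$.

The cofibration defining $P$ gives a closed 8-manifold $Z$ over $B(H')\times P$ that bounds over $B(H')$ and satisfies $(ub_2)[Z]=\pm u[V]$. As $x_2$ comes from $P$, we have $\gamma(x_2)=0$ and $x_2^2=0$. Hence
$$\Theta(Z)=\big(0,\ ([\kappa',x'x_2]+\gamma(x'x_2))[Z]\big),\tag{6.1}$$
where primes refer to $H'$.

Suppose $n_i=n$ is even. The class $x_ix_2$ is the suspension of $x_i\iota$, where $\iota\in H^1(S^1\cup_ne^2;\mathbb Z/n)$ satisfies $\iota^2=\frac n2\mathrm{Bock}(\iota)$. The formula for $\wp$ gives
$$\gamma(x_ix_2)=\tfrac{n^2}{2}\,x_ib_ib_2\pmod{2n}.\tag{6.2}$$

Take $n=2$, $H'=\mathbb Z/2$, $w=x_1$ and $V=SU(3)/SO(3)$. On $Z$ we have $x_1b_1b_2=z_1b_2=1$, and hence $\gamma(x_1x_2)=2$. The vanishing of $D(x_1^2x_2)$ and $Sq^1(x_1b_1x_2)$ gives $x_1^3x_2=1$. Also $v_4x_1x_2=x_1^2x_2^2=0$.

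The group $Q'/2$ is detected by $w_2^2$ and $v_4$. So $(\kappa'x_1x_2)[Z]=(3,\gamma(1))$ in $Q'/2$. Pushing forward along the map $(\mathbb Z/2)^2\to H$ given by $(a,a')$, we obtain a class $Z(a,a')$ on which $\Theta$ is (R3).

### Step 3: three summands of order $n>2$

*Claim. Let $H=(\mathbb Z/n)^3$, with $n>2$ a prime power. There is a class $Z$ for which $s_{123}$ is a unit and $\Theta(Z)$ lies in (R1).*

Let $H'$ have coordinates $x_1,x_3$. By [Ba] there is a simply connected 5-manifold $V$ with $H_2V=H'$ and $w_2=w$. Its linking form is nonsingular and skew-symmetric, so $(x_1b_3)[V]$ is a unit.

The map $\Omega_5(B(H'))\to H_5(K(H',2))$ is injective. Indeed $E^3_{4,1}=0$ by $(*)$, and $E^3_{3,2}=0$ because $D$ is injective on $H^3$. The target is killed by $n$, so $nV=0$.

Take $Z$ from Step 2, and subtract its image under the projection of $H$ that kills the third summand. If $w=0$, do the same for the first summand. This preserves $s_{123}$. The term $\gamma(x'x_2)$ in (6.1) vanishes, by (6.2) and $x_2^2=0$.

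It therefore suffices to find $Y\in\Omega_6(B(\mathbb Z^2))$ with $(\kappa'x')[Y]=(\kappa'x'x_2)[Z]$ in $Q'\otimes H'$. Then $\Theta(Z)=\Theta(Y\times S^2)$, and $Y\times S^2$ is free. Put
$$h=(x_1^2x_3x_2)[Z],\qquad h'=(x_1x_3^2x_2)[Z],\qquad h''=(x_3^3x_2)[Z].$$

*Case $w=0$.* Only $h$ and $h'$ occur. They have integer lifts of equal parity. This is clear for odd $n$, and for $4\mid n$ it follows from $Sq^2(x_1x_2x_3)=0$. Writing $t=2sx_1+2rx_3$, the polynomial $(hs^2r+h'sr^2)/2$ lies in $J_3$. Lemma 3.2 provides $Y$.

*Case $w=x_1$, so $4\mid n$.* Let $\omega=\frac12(p_1-3\gamma(x_1))\in H^4(B;\mathbb Z/n)$, defined by the corresponding homomorphism on $Q$. It reduces to $v_4$. The numbers that occur are $h,h',h''$ and $\Lambda=(\omega x_3x_2)[Z]$. Writing $t=sx_1+2rx_3$ with $s$ odd, the required polynomial is
$$\frac{h(s^2-1)r}{8}+\frac{h'sr^2}{4}+\frac{h''r^3}{6}-\frac{\Lambda r}{12}.$$
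It lies in $J_3$ if $h'$ is even and $\Lambda\equiv3h'+2h''$ mod 12. The first condition follows from $D(x_1x_2x_3)=0$. The congruence mod 3 is arranged by the choice of integer lifts. The congruence mod 4 says that $\Delta[Z]=0$, where
$$\Delta=x_2x_3\big(\omega-3x_1(x_2+x_3)-2x_2^2-3x_2x_3-2x_3^2\big)\in H^8(B;\mathbb Z/4).$$

On a free class, $\Delta$ is $-12$ times the integer obtained by evaluating $e^{x_1/2}(e^{x_2}-1)(e^{x_3}-1)\hat A$. So it vanishes there.

Now reduce $x_2,x_3$ mod 2. Their new Bocksteins are even, and $m_{11}(Z)=0$ because $Z$ bounds over $B(H')$. So $Z$ becomes free over $H''=\mathbb Z/n\oplus(\mathbb Z/2)^2$. Hence there is a $B(H'')$-manifold $T^9$ with $\partial T=Z-Z'$, where $Z'$ is free over $H$. We must show that $\Delta[\partial T]=0$.

The mod 4 classes $\omega,x_1,x_2^2,x_3^2$ extend over $T$, the last two as Pontryagin squares. So does $2x_2x_3(x_2^2+x_3^2)$. For $i=2,3$, extend $x_i$ to a mod 4 cochain on $T$ that is a cocycle mod 2. Its coboundary is $2o_i$, where $o_i\in H^3(T,\partial T;\mathbb Z/2)$ lifts $Sq^1x_i$. Therefore
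$$\Delta[\partial T]=2\sum_{(i,j)=(2,3),(3,2)}\big(v_4x_io_j+wx_i^2o_j\big)[T].$$
By the Wu and Cartan formulas, the $(i,j)$ summand is
$$Sq^4(x_io_j)+Sq^2(x_i^2o_j)=o_io_j^2+o_i^2o_j.$$
The two summands are equal, so they cancel. This proves the claim.

### Step 4: generation

Let $Z\in\Omega_8(B)$ be arbitrary. For even $n_i\ne0$, let $a_i$ be the element of order 2 in $\mathbb Z/n_i$.

We cancel each $s_{ijk}$ by a class involving only those three summands. If $n_i>2$, use Step 3 and the inclusion $(\mathbb Z/n_i)^3\to H$. If $n_i=2$ and $w(a_i)=0$, use $G(a_i+a_j+a_k)$. If $n_i=2$ and $w(a_i)=1$, use $Z(a_i+a_k,a_j)$.

All components of the fundamental class involving three summands are now free. So $(wb_ib_j)[Z]=0$ whenever $1,i,j$ are distinct. The Wu relation $D(b_ib_j)=0$ reads
$$m_{ij}+m_{ji}=(wb_ib_j)[Z].$$

Suppose $w$ vanishes on the elements of order 2. Then $wb_1$, when defined, is the reduction of an integral torsion class. So the matrix $(m_{ij})$ is symmetric.

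Otherwise $n_1=2$ and $w=x_1$. Then $m_{1j}=0$ for all $j$, because $b_1z_j=Sq^1(x_1z_j)+D(b_j^2)$. The classes $Z(a_1,a_j)$ cancel the $m_{j1}$. What remains is a symmetric matrix with zero first row.

In both cases the classes $G(a_i)$ and $G(a_i+a_j)$, with $w(a_i)=w(a_j)=0$, cancel the remaining matrix. The resulting class is free. So (R1)–(R3) generate $\mathcal R$. ∎

## 7. Proof of Corollary C

**(1)** The boundary sum of $M\times I$ with $k$ copies of the $E_8$ plumbing is a tight bordism from $M$ to $M\#k\Sigma$. It has $\theta=(8k,0)$.

For the other two parts, let $N=0$ and $w=0$. Let $T\subset\mathbb R^8$ be a regular neighbourhood of a 3-dimensional Moore complex with $H_2=H$. Then $\partial T$ has $H_2=H$, $H_3=0$ and $c=0$. Any two of its markings are joined by the bordism $T\sqcup T$, which has $\theta=0$. So $\partial T$ is a fixed point of $\mathrm{Aut}(H)$, and the fibre over $c=0$ is equivariantly isomorphic to $\mathcal K$.

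**(2)** By Theorem B(1), $\mathcal C=0$, so $\bar Q=Q$.

First consider $F=\mathbb Z$, and put $e=(2,0)$, $g=(0,\gamma(1))$. Write elements of $\mathbb Z\oplus\Gamma Q(F)$ as $(\sigma,\ r\gamma e+s[e,g]+t\gamma g)$. Then $\mathcal W(Q(F))$ is given by $r\equiv\sigma$ mod 8 and $s\equiv t$ mod 2.

The even integer-valued polynomials of degree at most 4 in one variable $j$ have basis $1$, $j^2$, $(j^4-j^2)/12$. So (R1) is given by $r\equiv\sigma$ mod 224, $s\equiv t$ mod 24 and $t$ even. The quotient is
$$\mathbb Z/28\oplus\mathbb Z/12\oplus\mathbb Z/2,\qquad\text{with coordinates }\ \tfrac{r-\sigma}8,\ \tfrac{t-s}2,\ t.$$

Now pass to $H=\mathbb Z/n$. For odd $n$, both $s$ and $t$ are read mod $n$, which leaves $\mathbb Z/28\oplus\mathbb Z/\gcd(n,3)$.

For even $n$, they are read mod $2n$ and $4n$, which leaves $\mathbb Z/28\oplus\mathbb Z/\gcd(n,12)\oplus\mathbb Z/2$. With $j=n/2$, the relation (R2) is $(0,\frac12(j^4-j^2),j)$. This element has order 2 if $8\nmid n$ and vanishes if $8\mid n$.

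In all cases $|\mathcal K|=28\gcd(n,24)$. An automorphism of $H$ is multiplication by an integer $a$ prime to $6n$, and it multiplies $g$ by $a^2\equiv1$ mod 24. So $\mathrm{Aut}(H)$ acts trivially, and the count follows.

**(3)** Let $H^\vee=\mathrm{Hom}(H,\mathbb F_p)$. In degrees at most 8, $H^*(X;\mathbb F_p)$ with its Bockstein is the polynomial de Rham complex of $H$. Hence $\mathcal C=H_7X$ is dual to the space of 2-forms with linear coefficients, so $\mathcal C\cong H\otimes\Lambda^2H$. The group $GL_2(\mathbb F_p)$ is transitive on its nonzero elements.

We have $\bar Q=\mathbb Z\oplus I^\vee$, where $I\subset S^2H^\vee$ consists of the quadratic forms whose differential vanishes at $c$. Localized at $p$, the forms $\mu$ and $\pi$ in (R1) are arbitrary integral forms. So $\mathcal K$ is the sum of $\mathbb Z/28$ and the dual of $\ker(S^2I\to S^4H^\vee)$.

If $c\ne0$, then $\dim I=1$ and this kernel is zero. We get 28 manifolds $M\#k\Sigma$, which are distinguished by the Eells–Kuiper invariant.

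If $c=0$, the kernel is spanned by $x_1^2\cdot x_2^2-(x_1x_2)\cdot(x_1x_2)$. The group $GL_2(\mathbb F_p)$ acts on it through the square of the determinant, with three orbits. This gives 84 more manifolds, for a total of 112. ∎

By [HL], these 112 manifolds all have the same suspension away from 2.

**Remark.** For $H_2=\mathbb Z/p$ and $H_3=0$, [Xu] states the count 28 for every odd prime. This agrees with Corollary C for $p\ge5$, but for $p=3$ we find 84. The extra invariant can be checked directly.

Write $(M,x)=\partial(W,x)$. Both $x^2$ and $p_1$ vanish on $M$, so the relative number $\big(x^2(p_1+x^2)\big)[W]\in\mathbb Z/3$ is defined. It vanishes on closed manifolds, since $p_1x^2=\mathcal P^1(x^2)=2x^4$. So it is an invariant of $M$, and it is unchanged by adding homotopy spheres. Attaching the handle of Lemma 2.1 with form $\langle e-g\rangle$ preserves the homology of $M$ and changes this invariant by $-1$.
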